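\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\He}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\ct}{\operatorname{ct}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\numberwithin{equation}{section}
\title{Hecke quotients of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $\Gamma$ be the mapping class group of a surface of genus $g\geqslant 5$ with at most one boundary component. We classify the projective complex representations of $\Gamma$ in which a nonseparating Dehn twist satisfies a quadratic equation with distinct roots. No bound on the dimension is assumed. It follows that the corresponding Hecke quotients of $\Gamma$ are finite dimensional and semisimple, that the Jones family of genus two representations has no analog in these genera, and that the only irreducible examples with infinite image are the Fibonacci representations. The proof is based on Hecke algebras of type A and the basic construction.
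\end{abstract}
\maketitle

\section{Introduction}
Let $\Sigma$ be a compact oriented surface of genus $g$ with one boundary component, and let $\Gamma$ be its mapping class group. The Dehn twists $T_c$ along nonseparating curves $c$ are conjugate to one another, generate $\Gamma$ and satisfy braid relations. So one can treat $\Gamma$ as a braid group and impose the Hecke relation
\begin{equation}\label{eq:Hecke}
(T_c-a)(T_c-b)=0,\qquad a,b\in\C^\times.
\end{equation}
Many natural representations of $\Gamma$ are only projective. We therefore impose (\ref{eq:Hecke}) in an arbitrary twisted group algebra of $\Gamma$, and call the result a {\it Hecke quotient} of $\Gamma$.

Jones discovered in \cite[Section 10]{J2} that in genus $2$ the Hecke quotients have a one-parameter family of five-dimensional representations. This raises the problem of determining the Hecke quotients in higher genus. Humphries showed in \cite{Hu} that the relation $T_c^2=1$ defines the group $\Sp_{2g}(\F_2)$. Matsumoto, Nishiyama and Yano, \cite{MNY}, approached the problem through reflection representations of Iwahori--Hecke algebras. To our knowledge, the general case has remained open. Even finite dimensionality is not evident, as the Coxeter group attached to the standard generators of $\Gamma$ is infinite for $g\geqslant 4$. Here we solve the problem for $g\geqslant 5$ and $a\neq b$.

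The answer involves the following projective representations, which are described in Subsection \ref{SS_examples}. We write $\phi,\bar\phi$ for $(1\pm\sqrt5)/2$.
$$\renewcommand{\arraystretch}{1.2}
\begin{array}{l|c|c}
 & \text{dimension} & \text{order of } b/a\\ \hline
\text{Weil representations } W^{\pm} & (3^g\pm1)/2 & 3\\
\text{twisted Weil representation } J & 3^g & 3\\
\text{theta representation } \Theta & 2^g & 4\\
\text{Fibonacci representation } F_g(0) & (2+\phi)^{g-1}+(2+\bar\phi)^{g-1} & 5\\
\text{Fibonacci representation } F_g(2) & \phi(2+\phi)^{g-1}+\bar\phi(2+\bar\phi)^{g-1} & 5
\end{array}$$
Each of them depends on the choice of a root of unity of the indicated order, and we allow all choices. Our main result says that, unless $b=-a$, there is nothing else.

\begin{Thm}\label{Thm:main}
Let $g\geqslant 5$, let $M$ be a complex vector space of any dimension, and let $\rho:\Gamma\rightarrow\PGL(M)$ be a homomorphism. Suppose that a lift of $\rho(T_c)$ satisfies (\ref{eq:Hecke}) with $a\neq b$. Then $M$ is a direct sum of finite dimensional irreducible subrepresentations. Each of them either factors through $\Sp_{2g}(\F_2)$ or is one of $W^+,W^-,J,\Theta,F_g(0),F_g(2)$.
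\end{Thm}

Applying this to the regular module, we see that every Hecke quotient with $a\neq b$ is finite dimensional and semisimple. Since $W^\pm,J,\Theta$ have finite image, the theorem also characterizes the Fibonacci representations by the minimal polynomial of a single group element, with no reference to a topological field theory. The case of a closed surface is included, see Remark \ref{Rem:closed}.

For $a=b$ there are non-semisimple representations, and we do not determine the Hecke quotient. For completeness we find its finite dimensional irreducible representations. Let $\Lambda^k_0$ denote the primitive part of $\Lambda^kH_1(\Sigma,\C)$.

\begin{Prop}\label{Prop:unip}
Let $g\geqslant 5$. The finite dimensional irreducible projective representations of $\Gamma$ satisfying (\ref{eq:Hecke}) with $a=b$ are $\Lambda^0_0,\ldots,\Lambda^g_0$.
\end{Prop}

Earlier classification theorems for representations of $\Gamma$ assume that the dimension is small: at most $2g$ in \cite{Ko}, at most $3g-3$ in \cite{KSZZ}, polynomial in $g$ in the recent preprint \cite{DR}. All representations in the table have exponential dimension. For the Fibonacci representations, Godfard proved a local rigidity theorem, \cite{Go}. Theorem \ref{Thm:main} provides a global uniqueness statement.

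Our argument rests on the fact that the boundary twist of a genus $2$ subsurface has two expressions in the braid group on six strands. So it imposes a relation on the Hecke algebra $\He_6$, and contents of Young diagrams show that few modules can satisfy it. We then pass from genus $2$ to genus $g$ using the basic construction of Jones, \cite{J1}.

Section \ref{S_gen} contains the facts on mapping class groups and Hecke algebras that we need, and the examples. Theorem \ref{Thm:main} is proved in Section \ref{S_proof}, and Proposition \ref{Prop:unip} in Section \ref{S_unip}. We assume $g\geqslant5$ throughout.

\section{Generalities}\label{S_gen}
\subsection{Mapping class groups}\label{SS_mcg}
Our reference for this subsection is \cite{FM}. By a curve we mean an isotopy class of nonseparating simple closed curves. The group $\Gamma$ is transitive on ordered pairs of curves meeting once, and on ordered $k$-tuples of disjoint curves with connected complement. The mapping class group of a compact surface of genus at least $3$ is perfect.

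Fix a chain $c_1,\ldots,c_{2g}$: consecutive curves meet once and the other pairs are disjoint. Let $d,d'$ be the boundary components of a regular neighborhood of $c_1\cup c_2\cup c_3$. Each of them meets $c_4$ once and misses the other $c_i$. We write $T_i$ for $T_{c_i}$. By a theorem of Humphries, $T_1,\ldots,T_{2g},T_d$ generate $\Gamma$.

A regular neighborhood $R_0$ of $c_1\cup\ldots\cup c_4$ has genus $2$ and one boundary component. It contains $d,d'$, and its mapping class group is generated by $T_1,\ldots,T_4,T_d$. The chain relations give
\begin{align}
&(T_1T_2T_3)^4=T_dT_{d'},\label{eq:chain3}\\
&(T_1T_2T_3T_4)^{10}=T_{\partial R_0}=(T_1T_2T_3T_4T_d)^6.\label{eq:chain5}
\end{align}
Similarly, $(T_1T_2)^6$ is the boundary twist of a one-holed torus.

The pairs in the $\Gamma$-orbit of $\{d,d'\}$ are the {\it bounding pairs of genus one}. We use two theorems of Johnson, \cite{Jo1,Jo2}. First, the Torelli group, i.e., the kernel of $\Gamma\twoheadrightarrow \Sp_{2g}(\Z)$, is normally generated by $T_dT_{d'}^{-1}$. Second, it becomes abelian modulo the normal closure of $(T_1T_2)^6$ and $T_{\partial R_0}$.

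\subsection{Lifts of Dehn twists}\label{SS_lifts}
Let $\rho:\Gamma\rightarrow\PGL(M)$ be a homomorphism. For operators $x,y$ we write $x\doteq y$ if they differ by a nonzero scalar factor.

\begin{Lem}\label{Lem:lifts}
Any lift of one element $\rho(T_c)$ extends to a family of lifts $t_c\in \GL(M)$, indexed by all curves, such that $\tilde h t_c\tilde h^{-1}=t_{h(c)}$ for every $h\in\Gamma$ and every lift $\tilde h$ of $\rho(h)$.
\end{Lem}
\begin{proof}
Let $t$ be the given lift. The stabilizer of $c$ acts on the line $\C t$ by a character, and we must show that it is trivial. The subgroup preserving the orientation of $c$ is a quotient of the mapping class group of $\Sigma$ cut along $c$, so it is perfect. If $c'$ meets $c$ once, then $T_{c'}T_c^2T_{c'}$ reverses the orientation of $c$. We can scale a lift $t'$ of $\rho(T_{c'})$ so that $tt't=t'tt'$, and then $t't^2t'$ commutes with $t$.
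\end{proof}

The operators $t_c,t_{c'}$ commute if $c,c'$ are disjoint, and satisfy the braid relation if $c,c'$ meet once. We say that $M$ is {\it trivial} if $\rho$ is. If $t_c,t_{c'}$ commute for a pair of curves meeting once, then $t_c=t_{c'}$ for all such pairs, and so $\rho(\Gamma)$ is cyclic. Thus:
\begin{equation}\label{eq:nontriv}
\text{if $M$ is nontrivial and $c,c'$ meet once, then } t_ct_{c'}\neq t_{c'}t_c.
\end{equation}

Now assume (\ref{eq:Hecke}). Rescaling the lifts, we get
$$(t_c-1)(t_c-r)=0.$$
Until Section \ref{S_unip} we assume $r\neq1$. Then $t_c=1+(r-1)e_c$ for an idempotent $e_c$. There are two such {\it normalizations}: division of all $t_c$ by $r$ replaces $(r,e_c)$ with $(r^{-1},1-e_c)$. Set $\tau=-r/(1-r)^2$. The braid relation for $e=e_c,e'=e_{c'}$ reads
\begin{equation}\label{eq:braid}
ee'e-\tau e=e'ee'-\tau e'.
\end{equation}
The element $\nu=(e-e')^2$ commutes with $e,e'$, and $ee'e=e(1-\nu)$. So (\ref{eq:braid}) is equivalent to
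\begin{equation}\label{eq:nu}
(e-e')(1-\tau-\nu)=0.
\end{equation}

\subsection{Hecke algebras of type A}\label{SS_Hecke}
Set $q=-r$, and let $\ell$ be the multiplicative order of $q$. Let $\He_n$ be the Hecke algebra of the symmetric group $S_n$, with generators $t_1,\ldots,t_{n-1}$ and relations $(t_i-1)(t_i+q)=0$. It acts on $M$ for $n\leqslant 2g+1$ via $t_i=t_{c_i}$. There is a second action of $\He_6$, via $t_1,\ldots,t_4,t_d$. To distinguish it we write $\He_6'$. The two actions agree on $\He_5$.

The following facts can be found in \cite{Ma}. The algebra $\He_n$ is semisimple if $\ell>n$. Every simple module is a subquotient of a Specht module $S^\lambda$, where $\lambda$ is a partition of $n$, and the restriction of $S^\lambda$ to $\He_{n-1}$ is given by removing boxes. In our labeling, $t_i=1$ on $S^{(n)}$. The change of normalization transposes partitions. The central element $z_n=(t_1\cdots t_{n-1})^n$ acts on $S^\lambda$ by
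\begin{equation}\label{eq:twist}
q^{\binom n2-\ct\lambda},
\end{equation}
where $\ct\lambda$ is the sum of the contents (column minus row) of the boxes of $\lambda$. The rank of a product of commuting idempotents $e_i$ on $S^\lambda$ is the same as for the symmetric group, so it is a Kostka number for the transpose of $\lambda$.

We need one non-semisimple case, that of $n=\ell=6$, see \cite{Ge}. If $\lambda$ is not a hook, then $S^\lambda$ is simple and projective. The hooks form one block, whose Brauer tree is a line with no exceptional vertex. Its simple modules are labeled by the hooks $\mu$ of size $5$. The module $L^\mu$ restricts to $S^\mu$ over $\He_5$, and $L^{(5)}=S^{(6)}$. Moreover,
\begin{equation}\label{eq:ext}
\operatorname{Ext}^1(L^\mu,L^{\mu'})=0
\end{equation}
unless the numbers of rows of $\mu$ and $\mu'$ differ by exactly one.

\subsection{Examples}\label{SS_examples}
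By $\Theta$ we denote the projective representation of $\Sp_{2g}(\Z)$ on theta functions of level two, or its complex conjugate. A transvection is diagonalizable, with two eigenvalues whose ratio has order $4$. By $W^\pm$ we denote the even and odd parts of a Weil representation of $\Sp_{2g}(\F_3)$. They are irreducible. In the Schr\"odinger model a transvection acts as multiplication by $\omega^{y^2}$, where $y\in\F_3$ and $\omega$ is a primitive cube root of $1$. The relation of $W^\pm$ to Hecke algebras is known from \cite{GJ}.

The Fibonacci representations come from the $SO(3)$ topological field theory at $p=5$, see \cite{BHMV}. It depends on a primitive fifth root of unity $\theta$ and has two colors, $0$ and $2$. The space $F_g(i)$ is attached to $\Sigma$ with boundary color $i$. It decomposes according to the color of a curve $c$, and $T_c$ acts on the two summands by $1$ and $\theta$, respectively. The summand of color $0$ is $F_{g-1}(i)$. We have $\dim F_2(0)=\dim F_2(2)=5$. The space $F_1(2)$ is one-dimensional, and all nonseparating twists act on it by $\theta$. By the gluing axiom, $T_1,T_2$ therefore have a common $\theta$-eigenvector in $F_g(i)$.

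We now construct $J$. The action of $\Gamma$ on a Heisenberg group that underlies it is known, see, e.g., \cite{BPS}. Let $\tilde H$ be the first homology of the unit tangent bundle of $\Sigma$ with coefficients in $\F_3$. The class $\zeta$ of the fiber is nonzero, and $\tilde H/\F_3\zeta=H_1(\Sigma,\F_3)$. We pull the intersection form back to $\tilde H$. An oriented curve $c$ has a tangent lift $\tilde c\in\tilde H$, and $T_c$ acts on $\tilde H$ by the transvection $v\mapsto v+\langle\tilde c,v\rangle\tilde c$, see \cite{Tr}. If homologous curves $c,c'$ cobound a subsurface of genus $h$, then $\tilde c-\tilde c'=\pm 2h\zeta$ by the Poincar\'e--Hopf theorem.

Let $r$ have order $3$. Consider the algebra generated by $U_v$, $v\in\tilde H$, with relations
$$U_vU_w=r^{-\langle v,w\rangle}U_{v+w},\qquad U_\zeta=r.$$
It is isomorphic to $\Mat_{3^g}(\C)$, and $\Gamma$ acts on it by automorphisms. So its simple module $J$ is a projective representation of $\Gamma$ with finite image. Set
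$$e_c=\tfrac13(1+U_{\tilde c}+U_{-\tilde c}),\qquad t_c=1+(r-1)e_c.$$
If $\langle\tilde c,v\rangle=1$, then evaluation on the three eigenspaces of $U_{\tilde c}$ gives $t_cU_vt_c^{-1}=r^{-1}U_vU_{\tilde c}=U_{v+\tilde c}$. Hence $t_c$ is a lift of $T_c$.

\begin{Lem}\label{Lem:J}
The following claims hold for $J$.
\begin{enumerate}
\item If $\{c,c'\}$ is a bounding pair of genus one, then $e_ce_{c'}=0$.
\item $J$ is irreducible. As an $\He'_6$-module, it is a direct sum of copies of $S^{(4,2)}$.
\item If $\{c_1,c'\}$ is a bounding pair of genus one, then $e_4e_3e_de_4=Ye_4$ for a linear combination $Y$ of $1,e_1,e_{c'}$.
\end{enumerate}
\end{Lem}
\begin{proof}
We have $U_{\tilde c'}=r^{\pm2}U_{\tilde c}$, so $e_c,e_{c'}$ are distinct spectral projectors of $U_{\tilde c}$. This gives (1), and shows that $1,e_c,e_{c'}$ span $\C[U_{\tilde c}]$. Consequently, the $t_c$ generate $\End(J)$. For the same reason, the $t_c$ with $c\subset R_0$ generate a subalgebra $\Mat_9(\C)$. The simple $\He_6$-modules of dimension $9$ are $S^{(4,2)}$ and $S^{(2,2,1,1)}$, and $e_1$ has rank $3$ only on the former. This proves (2).

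The product $e_4U_ve_4$ equals $U_ve_4$ if $\langle v,\tilde c_4\rangle=0$, and vanishes otherwise. The element $e_3e_d$ is a combination of the $U_v$ with $v$ in the span of $\tilde c_3,\tilde d$. Since $[d]=\pm[c_1]\pm[c_3]$, those $v$ that are orthogonal to $\tilde c_4$ lie in the span of $\tilde c_1,\zeta$. So (3) holds with $Y\in\C[U_{\tilde c_1}]$.
\end{proof}

\begin{Rem}\label{Rem:closed}
The mapping class group of the closed surface is the quotient of $\Gamma$ by the normal closure of a bounding pair map of genus $g-1$. The representations $W^\pm,\Theta,F_g(0)$ descend to it, while $F_g(2)$ does not. By the formula for $\tilde c-\tilde c'$, the representation $J$ descends if and only if $g\equiv1\pmod 3$.
\end{Rem}

\section{Proof of the main theorem}\label{S_proof}
\subsection{Scheme of the proof}
We may assume that $M$ is nontrivial. If $r=-1$, then $t_c^2=1$, and $\rho$ factors through the finite group $\Sp_{2g}(\F_2)$ by \cite{Hu}. So we also assume $r\neq-1$.

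Let us say that a normalized representation is
\begin{itemize}
\item of {\it type F} if $r$ has order $5$ and it is a direct sum of copies of $S^{(3,3)},S^{(5,1)}$ over $\He_6'$;
\item of {\it type W} if $r$ has order $3$ and it is a direct sum of copies of $S^{(3,3)},L^{(4,1)}$ over $\He_6'$;
\item of {\it type J} if $r$ has order $3$ and it is a direct sum of copies of $S^{(4,2)}$ over $\He_6'$.
\end{itemize}
The argument has three steps.
\begin{itemize}
\item[(I)] If the order of $r$ is even or infinite, we use (\ref{eq:chain3}) to show that the Torelli group acts trivially, and deduce that $M$ is a sum of copies of $\Theta$. This is Subsection \ref{SS_even}.
\item[(II)] If the order is odd, we use (\ref{eq:chain5}) and the lantern relation to decompose $M$ into summands that are trivial or, when suitably normalized, of type F, W or J. This takes Subsections \ref{SS_odd} and \ref{SS_lantern}.
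\item[(III)] In Subsection \ref{SS_basic} we classify the representations of these three types.
\end{itemize}

\subsection{Parameters of even or infinite order}\label{SS_even}
\begin{Lem}\label{Lem:Cliff}
Suppose that $r^2=-1$ and $(e_c-e_{c'})^2=1/2$ for curves $c,c'$ meeting once. Then the involutions $\gamma_c=t_c^2=1-2e_c$ anticommute for such curves, and $t_dt_{d'}\doteq\gamma_1\gamma_3$. In particular, $t_dt_{d'}$ is not a scalar.
\end{Lem}
\begin{proof}
The first claim is the equality $(\gamma_c-\gamma_{c'})^2=2$. We have $t_c\doteq1-r\gamma_c$, and hence $t_2\gamma_1t_2\doteq\gamma_1$. Therefore
$$t_dt_{d'}\doteq z_4=t_1^2\cdot t_2t_1^2t_2\cdot t_3t_2t_1^2t_2t_3\doteq\gamma_1\cdot\gamma_1\cdot\gamma_1\gamma_3=\gamma_1\gamma_3.$$
This operator anticommutes with $\gamma_4$.
\end{proof}

\begin{Prop}\label{Prop:even}
If $r\neq-1$ has even or infinite order, then $r^2=-1$ and $M$ is a direct sum of copies of $\Theta$.
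\end{Prop}
\begin{proof}
{\it Step 1}. We show that $t_d=t_{d'}$. By (\ref{eq:twist}), the eigenvalues of $z_4$ are among $1,r^4,r^6,r^8,r^{12}$. On the other hand, $z_4\doteq t_dt_{d'}$, and $t_dt_{d'}$ has eigenvalue $1$ or $r^2$ where $e_d=e_{d'}$, and eigenvalue $r$ where $e_d\neq e_{d'}$. As $r$ is not a power of $r^2$, either $e_{d'}=e_d$ or $e_{d'}=1-e_d$.

Suppose the latter, and set $\nu=(e_4-e_d)^2$. Then $(e_4-e_{d'})^2=1-\nu$. Applying (\ref{eq:nu}) to both pairs, we get
$$\nu(1-\tau-\nu)=0=(1-\nu)(\nu-\tau).$$
Since $\tau\neq0$, this forces $\tau=1/2$ and $\nu=1/2$. The equality $\tau=1/2$ means that $r^2=-1$. But $t_dt_{d'}=r$ is a scalar, which contradicts Lemma \ref{Lem:Cliff}.

{\it Step 2}. By Step 1, $\rho$ factors through $\Sp_{2g}(\Z)$. In particular, $z_3^2$ is a scalar. We claim that $z_3$ is a scalar. Otherwise, it has exactly two eigenvalues, which are opposite and lie in $\{1,q^3,q^6\}$. If one of them is $q^3$, then $q^3=-1$ and $r^3=1$, which is excluded. So $q^6=-1$, the algebra $\He_3$ is semisimple, and $S^{(2,1)}$ does not occur in $M$. This contradicts (\ref{eq:nontriv}).

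{\it Step 3}. Set $v=[c_1]$, $w=[c_4]$, and write $\mathsf T_x\in\Sp_{2g}(\Z)$ for the transvection along $x$. The element $(T_1T_2)^3$ negates $v$, fixes $w$, and lies in $\ker\rho$. So $\ker\rho$ contains the commutator $\mathsf T_{w+v}\mathsf T_{w-v}^{-1}$. Conjugating by an element that fixes $v$ and sends $w$ to $w+v$, we see that it contains $\mathsf T_{w+2v}\mathsf T_w^{-1}$. The ratio of these two elements is $\mathsf T_v^4$. Hence $r^4=1$, i.e., $r^2=-1$.

{\it Step 4}. Now $\He_3$ is semisimple and $1,q^3,q^6$ are distinct. By Step 2 and (\ref{eq:nontriv}), $M$ is a sum of copies of $S^{(2,1)}$. There $e_1-e_2$ is invertible, so (\ref{eq:nu}) gives $(e_1-e_2)^2=1/2$. By Lemma \ref{Lem:Cliff} and Step 1, $\gamma_d=\pm\gamma_1\gamma_3$. The change of normalization negates all $\gamma_c$, so we may assume that the sign is $+$. The elements $\gamma_1,\ldots,\gamma_{2g}$ generate a copy of $\Mat_{2^g}(\C)$, because their commutation form over $\F_2$ is nondegenerate. All the operators $t_1,\ldots,t_{2g},t_d$ lie in this algebra and are given by formulas depending only on $r$. So, for each of the two values of $r$, the space $M$ is a sum of copies of a uniquely determined representation of dimension $2^g$. These two representations are complex conjugate. Applying this conclusion to $\Theta$, we identify them with the two versions of $\Theta$.
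\end{proof}

\subsection{Parameters of odd order}\label{SS_odd}
\begin{Prop}\label{Prop:odd}
Suppose that $r$ has odd order. Then one of the following holds.
\begin{enumerate}
\item The order is $5$, and $M$ is of type F for one of the normalizations.
\item The order is $3$, and $M$ is a direct sum of subrepresentations $M',M''$, possibly zero. For one normalization, $M'$ is of type W. For the other, $M''$ is a direct sum of copies of $S^{(4,2)},S^{(6)}$ over $\He'_6$.
\end{enumerate}
\end{Prop}
\begin{proof}
Here $\ell$ is twice the order of $r$, so $\He_5$ is semisimple. By (\ref{eq:chain5}), the element $z_6z_5^{-2}\in\He_6'$ acts on $M$ by a scalar. On the $\He_5$-summand $S^\mu$ of $S^\lambda$ it acts by $q^{k-5}$, where $k=2\ct\mu-\ct\lambda$. So the residue of $k$ modulo $\ell$ is an invariant of $M$. Transposition changes the sign of $k$. Up to transposition, the values are as follows.
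$$\begin{array}{c|c|c}
\lambda&\mu&k\\ \hline
(6)&(5)&5\\
(5,1)&(5),\ (4,1)&11,\ 1\\
(4,2)&(4,1),\ (3,2)&5,\ -1\\
(4,1,1)&(4,1),\ (3,1,1)&7,\ -3\\
(3,3)&(3,2)&1\\
(3,2,1)&(3,2),\ (3,1,1),\ (2,2,1)&4,\ 0,\ -4
\end{array}$$

First let $\ell\geqslant10$, so that $\He_6$ and $\He_7$ are semisimple. The value of $k$ is constant modulo $\ell$ only for rectangles and, if $\ell=10$, for hooks. Comparing the values, we find that up to transposition the set of $\He_6'$-constituents of $M$ is contained in one of
$$\{(6),(1^6)\},\qquad\{(3,3)\},\qquad\{(4,1,1)\},$$
or else $\ell=10$ and it is contained in $\{(3,3),(5,1)\}$. The first option contradicts (\ref{eq:nontriv}). Every partition of $7$ contains a partition of $5$ other than $(3,2)$, and also one other than $(4,1),(3,1,1)$. Since the action of $\He_5$ extends to $\He_7$, this excludes the second and third options. So (1) holds.

Now let $\ell=6$. Suppose $k\equiv3$. The only possible composition factor over $\He_6'$ is $L^{(3,1,1)}$, so $M$ is isotypic over $\He_5$. Then $L^{(3,1,1)}$ is also the only composition factor over $\He_6$, and $M$ is semisimple over $\He_6$ by (\ref{eq:ext}). This module remains simple over $\He_5$. Hence $t_5$ lies in the image of $\He_5$ and commutes with $t_6$, contrary to (\ref{eq:nontriv}).

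The module $S^{(3,2,1)}$ cannot occur, so $k\equiv\pm1$. Choose the normalization with $k\equiv1$. The composition factors over $\He'_6$ are then among
$$S^{(3,3)},\ L^{(4,1)};\qquad S^{(2,2,1,1)},\ L^{(1^5)}.$$
By (\ref{eq:ext}), $M$ is semisimple over $\He_6'$. Let $M'$ be the sum of the first two isotypic components, and $M''$ the sum of the last two. The $\He_5$-constituents of $M'$ are among $(4,1),(3,2)$, and those of $M''$ are among $(2,2,1),(2,1,1,1),(1^5)$. So the projection onto $M'$ lies in the image of $\He_5$, and commutes with $t_i$ for $i\geqslant6$.

It remains to show that it commutes with $t_5$. In view of their restrictions to $\He_5$, the composition factors of $M$ over $\He_6$ lie in the two lists
$$S^{(4,2)},\ S^{(3,3)},\ L^{(4,1)};\qquad S^{(2,2,1,1)},\ S^{(2,2,2)},\ L^{(2,1,1,1)},\ L^{(1^5)}.$$
There are no extensions between modules from different lists. So $M$ splits accordingly over $\He_6$, and restriction to $\He_5$ shows that the summands are $M'$ and $M''$. This proves (2).
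\end{proof}

\subsection{The lantern relation}\label{SS_lantern}
In this subsection $r$ has order $3$, and $M$ is a direct sum of copies of $S^{(4,2)}$ and $S^{(6)}$ over $\He_6'$. We assume that $S^{(4,2)}$ occurs, since otherwise $M$ is trivial.

For a curve $c\subset R_0$, the operator $e_c$ is the image of an element of $\He'_6$ that does not depend on the representation. This element acts by $0$ on $S^{(6)}$. So Lemma \ref{Lem:J} implies $e_de_{d'}=0$ on $M$. By conjugation,
\begin{equation}\label{eq:orth}
e_ce_{c'}=0\quad\text{for all bounding pairs $\{c,c'\}$ of genus one}.
\end{equation}
The product $e_1e_4$ has rank $1$ on $S^{(4,2)}$. Therefore
\begin{equation}\label{eq:nonzero}
e_ce_{c'}\neq0\quad\text{for disjoint $c,c'$ with connected complement}.
\end{equation}

Let $R$ be a subsurface of genus $2$ with one boundary component. The $t_c$ with $c\subset R$ generate a conjugate of the image of $\He_6'$. Let $\pi_R$ be the central idempotent of this algebra corresponding to $S^{(6)}$. Then $\pi_Re_c=0$ for $c\subset R$, and $1-\pi_R$ lies in the ideal of this algebra generated by these $e_c$. By (\ref{eq:twist}), $z_3^2=1$, and $z_5^2$ acts by $r$ on both $S^{(4,1)}$ and $S^{(3,2)}$. So the boundary twist of a one-holed torus lies in $\ker\rho$, and
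$$s_R=\pi_R+r(1-\pi_R)$$
is a lift of $\rho(T_{\partial R})$.

Fix a curve $c$ and one of its sides. A {\it handle} for $c$ is a one-holed torus $P$ disjoint from $c$, together with an embedded arc joining the chosen side of $c$ to $\partial P$. The band sum $c_P$ of $c$ and $\partial P$ along this arc forms a bounding pair of genus one with $c$. For disjoint handles $P,Q$, let $c_{PQ}$ be the band sum with both $\partial P$ and $\partial Q$. The curves $c,c_{PQ}$, together with $\partial P,\partial Q$, bound a four-holed sphere. The lantern relation for it gives
\begin{equation}\label{eq:lantern}
s_R\,t_{c_P}t_{c_Q}=\kappa\, t_ct_{c_{PQ}}.
\end{equation}
Here $R\supset P\cup Q$ is a genus $2$ subsurface disjoint from $c$ and $c_{PQ}$. The scalar $\kappa$ is the same for all such configurations, since they form one $\Gamma$-orbit. Write
$$u=e_c,\qquad u'=e_{c_{PQ}},\qquad x_P=e_{c_P},\qquad x_Q=e_{c_Q}.$$
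By (\ref{eq:orth}), each of $u,u'$ is orthogonal to each of $x_P,x_Q$.

\begin{Lem}\label{Lem:kappa}
We have $\kappa=1$.
\end{Lem}
\begin{proof}
Pick curves $\alpha\subset P$, $\beta\subset Q$. The idempotents $e_\alpha,e_\beta,u,u'$ commute with all terms of (\ref{eq:lantern}). On the space $ue_\alpha M$, which is nonzero by (\ref{eq:nonzero}), the relation becomes $r=\kappa\, r\,t_{c_{PQ}}$. So $\kappa\in\{1,r^{-1}\}$.

Suppose $\kappa=r^{-1}$. Consider the space $N=e_\alpha e_\beta M$, also nonzero. There $s_R=r$, so $t_{c_P}t_{c_Q}=r\,t_ct_{c_{PQ}}$. It follows that $x_P,x_Q$ commute on $N$, and that on each joint eigenspace
$$x_P+x_Q-u-u'\equiv1\pmod 3.$$
By orthogonality, either $u=u'=1$ and $x_P=x_Q=0$, or $u=u'=0$ and $x_P+x_Q=1$. Thus $u+x_P+x_Q=1$ on $N$.

Take a third handle $P'$ disjoint from $P,Q$. The same argument applies on $N$ to the pairs $P,P'$ and $Q,P'$, because each of the corresponding subsurfaces $R$ contains one of $\alpha,\beta$ and misses the other. The three equations give $2x_P=1-u$ on $N$. As $x_P,u$ are idempotents, $x_P=0$ and $u=1$ on $N$. This is impossible, since an element of $\Gamma$ fixes $\alpha,\beta$ and takes $c$ to $c_P$.
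\end{proof}

\begin{Prop}\label{Prop:lantern}
The representation $M$ is the direct sum of a trivial representation and one of type J. On the latter, $e_{c_P}=e_{c_Q}$ for any disjoint handles $P,Q$ for a curve $c$.
\end{Prop}
\begin{proof}
On $uM$, relation (\ref{eq:lantern}) now reads $s_R=r\,t_{c_{PQ}}$. So $s_R$ does not have eigenvalue $1$ there. In other words, $\pi_Re_c=0$, and this holds for every genus $2$ subsurface $R$ with one boundary component and every curve $c$ disjoint from it. If $R'$ is another such subsurface, disjoint from $R$, we get $\pi_R(1-\pi_{R'})=0$. By symmetry, $\pi_R=\pi_{R'}$.

Since $g\geqslant5$, we can choose $R'$ disjoint from $R_0\cup c_5$. Hence $\pi_{R_0}$ commutes with $t_5$. It clearly commutes with the other generators $t_i$ and with $t_d$. Its image is a trivial representation and its kernel is of type J.

On the kernel, $s_R=r$ for all $R$. As in the previous proof, $x_P,x_Q$ commute there, and now $x_P+x_Q-u-u'\equiv-1\pmod3$. On a joint eigenspace where $x_P$ or $x_Q$ is nonzero, we have $u=u'=0$, and so $x_P=x_Q=1$. Therefore $x_P=x_Q$.
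\end{proof}

\subsection{From genus $2$ to genus $g$}\label{SS_basic}
In a representation of type F, W or J, the $\He_3$-module $S^{(1,1,1)}$ does not occur. So both sides of (\ref{eq:braid}) vanish, and we have the Temperley--Lieb relations
\begin{equation}\label{eq:TL}
\begin{aligned}
e_ce_{c'}e_c&=\tau e_c&&\text{if $c,c'$ meet once},\\
e_ce_{c'}&=e_{c'}e_c&&\text{if $c,c'$ are disjoint}.
\end{aligned}
\end{equation}

\begin{Lem}\label{Lem:basic}
Let $\B$ be a unital algebra generated by idempotents $e_1,\ldots,e_{2g},e_d$ satisfying (\ref{eq:TL}). Let $\A$ be the unital subalgebra generated by $e_1,\ldots,e_4,e_d$. Suppose that $\A e_4\A=\A$ and that
\begin{equation}\label{eq:Y}
e_4e_3e_de_4=Ye_4\quad\text{for some $Y\in\A$ commuting with $e_5$}.
\end{equation}
Then the idempotent $f=e_6e_8\cdots e_{2g}$ commutes with $\A$, and we have $f\B f=\A f$ and $\B f\B=\B$.
\end{Lem}
\begin{proof}
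Let $\mathcal C$ be the centralizer of $e_5$ in $\A$. Consider its unital subalgebras $\mathcal P_0=\langle e_1,e_2\rangle$ and $\mathcal P=\langle e_1,e_2,e_3,e_d\rangle$. By (\ref{eq:TL}), $\mathcal P$ is generated as a $\mathcal P_0$-bimodule by $1,e_3,e_d,e_3e_d$. As $e_4$ commutes with $\mathcal P_0$, (\ref{eq:Y}) gives $e_4\mathcal Pe_4\subset\mathcal Ce_4$. Induction on the number of occurrences of $e_4$ in a monomial yields $\A=\mathcal P+\mathcal Ce_4\mathcal P$. Hence $e_5\A e_5\subset\A e_5$.

For $n\geqslant5$, let $\A_n$ be the unital subalgebra generated by $e_d,e_1,\ldots,e_{n-1}$. So $\A_5=\A$ and $\A_{2g+1}=\B$. We have just shown that
$$\A_{n+1}=\A_n+\A_ne_n\A_n$$
holds for $n=5$. If it holds for some $n<2g$, then $e_{n+1}\A_{n+1}e_{n+1}=\A_ne_{n+1}$, because $e_{n+1}$ commutes with $\A_n$. So it holds for $n+1$ as well. It follows that $e_n\A_{n+1}e_n=\A_{n-1}e_n$ for $6\leqslant n\leqslant 2g$. Applying this for $n=2g,2g-2,\ldots,6$, we get $f\B f=\A f$.

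By (\ref{eq:TL}), $e_{2j}$ generates the same two-sided ideal of $\A_{2j+1}$ as $e_4$, namely the unit ideal. Suppose that $f'=e_6e_8\cdots e_{2j-2}$ generates the unit ideal of $\A_{2j-1}$. Since $e_{2j}$ commutes with $\A_{2j-1}$, it lies in the ideal of $\A_{2j+1}$ generated by $f'e_{2j}$. So $\B f\B=\B$ follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
By Propositions \ref{Prop:even}, \ref{Prop:odd} and \ref{Prop:lantern}, it remains to treat the three types. Fix a type and a value of $r$. Take any finite collection of representations with these data, and let $\B$ be the algebra generated by the operators $e_1,\ldots,e_{2g},e_d$ on their direct sum. The subalgebra $\A$ is the image of $\He_6'$. It is semisimple, and $e_4$ is nonzero on each of its simple modules, so $\A e_4\A=\A$.

Let us check (\ref{eq:Y}) in types F and W. On $S^{(5,1)}$, and hence on its subquotient $L^{(4,1)}$, we have $e_1e_3=e_3e_d=0$. On $S^{(3,3)}$, the commuting idempotents $e_1e_3$, $e_3e_d$ and their product all have rank $1$. So $e_3e_d=e_1e_3$ in all cases, and we take $Y=\tau e_1$.

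In type J, let $P$ be a regular neighborhood of $c_4\cup d$. Make it a handle for $c_1$ using an arc in a neighborhood of $c_1\cup c_2\cup c_3$. Then $c'=(c_1)_P$ lies in $R_0$. By Lemma \ref{Lem:J}(2), the identity of Lemma \ref{Lem:J}(3) holds on $S^{(4,2)}$, and hence in $\A$. Remove from $\Sigma$ the handle $P$ with its arc, and the curves $c_1,c_5$. What is left is connected and has genus $g-3$. So it contains a second handle $Q$ for $c_1$, attached on the same side. By Proposition \ref{Prop:lantern}, $e_{c'}=e_{(c_1)_Q}$, and this idempotent commutes with $e_5$. Thus (\ref{eq:Y}) holds.

By Lemma \ref{Lem:basic}, the functor $V\mapsto fV$ is a Morita equivalence between $\B$ and the quotient $\A f$ of $\A$. So $\B$ is finite dimensional and semisimple. It has at most two simple modules in types F and W, and at most one in type J. An isomorphism of $\B$-modules is an isomorphism of projective representations, since $T_1,\ldots,T_{2g},T_d$ generate $\Gamma$. Therefore it is enough to exhibit, for each $r$, that many pairwise non-isomorphic irreducible representations of the given type, and to include them in the collection together with $M$.

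In type J this is done by Lemma \ref{Lem:J}(2).

The representations $W^\pm$ are irreducible and nontrivial, so each is of type W or J for a suitable normalization. They satisfy $e_d=e_{d'}\neq0$, so type J is excluded by (\ref{eq:orth}). Complex conjugation preserves the type and inverts $r$. Hence both dimensions $(3^g\pm1)/2$ occur in type W for each $r$ of order $3$.

By Proposition \ref{Prop:odd}, each $F_g(i)$ is of type F for one of the normalizations. In type F, the operators $t_1,t_2$ have no common $r$-eigenvector. As $T_1,T_2$ have a common $\theta$-eigenvector in $F_g(i)$, we conclude that $r=\theta^{-1}$ and that $e_c$ is the projection onto the summand of color $0$. So $fF_g(i)=F_2(i)$ has dimension $5$, and is a simple $\A$-module. It follows that $F_g(0),F_g(2)$ are irreducible. They have different dimensions, and so they exhaust type F.
\end{proof}

\section{The case of equal roots}\label{S_unip}
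Here $r=1$ and $q=-1$. The simple $\He_n$-modules $D^\lambda$ are labeled by the partitions $\lambda$ of $n$ with distinct parts, and $D^{(3,2,1)}=S^{(3,2,1)}$ is projective.

\begin{Lem}\label{Lem:321}
If $(t_c-1)^2=0$ on a projective representation $M$ of $\Gamma$, then $S^{(3,2,1)}$ does not occur in the restriction of $M$ to $\He_6$.
\end{Lem}
\begin{proof}
By (\ref{eq:twist}), $z_6$ acts by $-1$ on $S^{(3,2,1)}$ and by $1$ on all other Specht modules. The chain relation gives $z_6\doteq t_xt_{x'}$ for disjoint curves $x,x'$ that meet $c_6$ once. So $z_6$ has a single eigenvalue. If $S^{(3,2,1)}$ occurs, then $M$ is a sum of copies of it, $z_6$ is a scalar, and $t_{x'}=t_x^{-1}$. Set $v=t_6-1$, $w=t_x-1$. The braid relations of $t_6$ with $t_x^{\pm1}$ read $v\pm vwv=\pm w+wvw$. They imply $v=wvw$. Then $vw=0$, and so $v=0$. Thus $M$ is trivial, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:unip}]
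A transvection satisfies $(t-1)^2=0$ on exterior powers, so each $\Lambda^k_0$ satisfies the relation. These $g+1$ modules are simple and pairwise non-isomorphic over $\He_{2g+1}$, because $T_1,\ldots,T_{2g}$ generate a Zariski dense subgroup of $\Sp_{2g}(\C)$, \cite{AC}.

We claim that every other simple $\He_{2g+1}$-module contains $S^{(3,2,1)}$ upon restriction. We use the modular branching rule, \cite{Br}: if $\mu$ has distinct parts and is obtained from $\lambda$ by removing a normal box, then $D^\mu$ is a composition factor of the restriction of $D^\lambda$. In particular, this applies to a removable box such that no addable box above it has content of the same parity. Take the last box in row $j$, where $j$ is maximal with $\lambda_j=\lambda_1-j+1>0$. It has this property, and its removal leaves the parts distinct. The number of rows drops only if $\lambda$ is a staircase. Repeating this, we reach $(3,2,1)$ from any $\lambda$ with at least three rows. There are exactly $g+1$ partitions of $2g+1$ with at most two rows. Together with Lemma \ref{Lem:321} for the $\Lambda_0^k$, this proves the claim.

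Now let $M$ be finite dimensional and irreducible, with $(t_c-1)^2=0$. Then $\End(M)$ is a semisimple $\Gamma$-module. The group $\Gamma$ is the fundamental group of the moduli space of genus $g$ curves with a nonzero tangent vector. The homomorphism from the braid group on $2g+1$ strands given by $T_1,\ldots,T_{2g}$ is induced by a morphism to this variety, namely by the family $y^2=\prod_{i=1}^{2g+1}(x-x_i)$. By a theorem of Mochizuki, \cite[Theorem 25.30]{Mo}, the pull-back of a semisimple local system under a morphism of smooth quasi-projective varieties is semisimple. So the Zariski closure of the image of the braid group in $\PGL(M)$ is reductive, and $M$ is a semisimple $\He_{2g+1}$-module. By Lemma \ref{Lem:321} and the claim, it is a sum of modules $\Lambda^k_0$.

In particular, $z_3^2=z_5^2=1$ on $M$. By Johnson's theorems, the image of the Torelli group in $\PGL(M)$ is abelian. It is generated by the conjugates of the unipotent operator $t_dt_{d'}^{-1}$. Unipotent operators that commute up to a scalar commute, so these conjugates have a nonzero common fixed space. That space is $\Gamma$-stable, and hence $t_d=t_{d'}$. Now (\ref{eq:chain3}) shows that $t_d$ is the unipotent square root of $z_4$, which is a polynomial in $z_4$. Therefore $M$ is simple over $\He_{2g+1}$, and an isomorphism $M\cong\Lambda^k_0$ of $\He_{2g+1}$-modules also intertwines $t_d$.
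\end{proof}

\end{document}
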